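\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{subproof}{\begin{proof}\renewcommand{\qedsymbol}{$\diamond$}}{\end{proof}}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\FG}{\mathcal{F}(\Gamma)}
\newcommand{\del}{\backslash}
\DeclareMathOperator{\cl}{cl}

\title{Chains, linkages, and Rota's Conjecture for finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a group. A matroid is \emph{$\Gamma$-frame} if it is the frame matroid of a graph with gains in $\Gamma$. Equivalently, its simplification is a restriction of a Dowling geometry over $\Gamma$.

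We prove that, for every finite group $\Gamma$, the class of $\Gamma$-frame matroids has finitely many excluded minors. This is the analogue of Rota's Conjecture for Dowling geometries, and was conjectured by Funk, Mayhew, and Newman. The proof uses no structure theorem for graph or matroid minors, but it gives no explicit bound.

In particular, the class of signed-graphic matroids has finitely many excluded minors.
\end{abstract}

\section{Introduction}

Kahn and Kung \cite{KK} showed that, degenerate cases aside, there are two kinds of varieties of matroids. One comes from the projective geometries over a finite field, and the other from the Dowling geometries \cite{Dow} over a finite group. Rota's Conjecture concerns the first kind. Write $\FG$ for the class of frame matroids of graphs with gains in a group $\Gamma$. The counterpart for the second kind is the following.

\begin{conjecture}[Funk, Mayhew, and Newman \cite{FMN}]\label{con}
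If $\Gamma$ is finite, then $\FG$ has finitely many excluded minors.
\end{conjecture}

This is the case of the whole class in \cite[Conjecture 1.3]{FMN}, which asks the same of each minor-closed subclass. See \cite{BCFM,Wal} for recent discussions.

Tutte \cite{Tut59} settled the conjecture for the trivial group, where $\FG$ is the class of graphic matroids. For the group of order two, Qin, Slilaty, and Zhou \cite{QSZ} found the regular excluded minors. For cyclic groups the conjecture would follow from Rota's Conjecture together with well-quasi-ordering over finite fields, both announced by Geelen, Gerards, and Whittle \cite{GGW}. For the other finite groups that route is closed, since $\FG$ then contains matroids representable over no field. Among related classes, the bicircular matroids have finitely many excluded minors \cite{DFGR}. The class of all frame matroids has infinitely many \cite{CG}, and so does $\FG$ for each infinite $\Gamma$ \cite{DFP}.

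Our main result confirms the conjecture.

\begin{theorem}\label{thm:main}
For every finite group $\Gamma$, the class $\FG$ has finitely many excluded minors.
\end{theorem}

Two features separate this problem from the corresponding one for biased graphs, as is discussed in \cite{BCFM}. An excluded minor need not come from a graph at all, and its proper minors may come from many different graphs.

Our strategy is taken from Mayhew, Whittle, and van Zwam \cite{MWZ}, who built on Geelen, Gerards, and Kapoor \cite{GGK}. They use a stabilizer to make representations of different single-element deletions compatible. They merge these into one candidate representation, whose failure is witnessed by an \emph{incriminating set}. Then, assuming a conjecture on fragile matroids, they keep the witness in a proper minor. To carry out this plan for gain graphs, with no assumption, we need two concepts.

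A \emph{$k$-chain} in a matroid is a strictly increasing sequence of sets $A_i$ with $\lambda(A_i)\le k$. A $k$-chain in a graph is a strictly increasing sequence of edge sets, each sharing at most $k$ vertices with its complement. Given $w:\mathbb N\to\mathbb N$, a matroid or graph is \emph{$w$-shallow} if, for every $k$, it has no $k$-chain with $w(k)$ terms.

\begin{theorem}\label{thm:shallow}
For every finite group $\Gamma$ there is a function $w$ such that all excluded minors for $\FG$ are $w$-shallow.
\end{theorem}

A \emph{linkage} is a set of vertex-disjoint paths; paths with one vertex are allowed. Two linkages in a gain graph are \emph{equivalent} if they join the same pairs of vertices with the same gains. The next result takes the place of the assumption on fragile matroids.

\begin{theorem}\label{thm:link}
For every finite group $\Delta$, integers $k,s$, and function $w$, there is an integer $n$ with the following property. Let $L$ be a linkage of at most $k$ paths in a $w$-shallow $\Delta$-gain graph, and let $W_1,\dots,W_n$ be disjoint sets of at most $s$ vertices. Then some linkage equivalent to $L$ avoids some $W_i$.
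\end{theorem}

Theorem \ref{thm:link} is a relative of the unique linkage theorem of Robertson and Seymour \cite{RS}; see also \cite{KW}. Linkages with gains in a finite abelian group were studied by Huynh \cite{Huy}. Our proof does not use these results.

Section \ref{sec:gain} reviews gain graphs. Sections \ref{sec:conn} and \ref{sec:link} prove Theorems \ref{thm:shallow} and \ref{thm:link}. In Section \ref{sec:skel} we attach a $3$-connected graph to a very large excluded minor, and show how to move an incriminating set within it. Section \ref{sec:stab} contains our substitute for a stabilizer. We prove Theorem \ref{thm:main} in Section \ref{sec:proof}, and record some consequences in Section \ref{sec:app}.

For matroid terminology see Oxley \cite{Ox}. We write $\sqcap(X,Y)=r(X)+r(Y)-r(X\cup Y)$ and $\lambda(X)=\sqcap(X,E-X)$. The \emph{nullity} of $X$ is $|X|-r(X)$. We reserve the word \emph{connected} for graphs, and call $X$ \emph{nonseparable} if $M|X$ is a connected matroid. From now on $\Gamma$ is a fixed finite group.

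\section{Gain graphs and representations}\label{sec:gain}

An edge of a graph is a \emph{link}, with two distinct ends, a \emph{half-edge}, with one end, or \emph{loose}, with none. Loose edges serve only to represent matroid loops. We identify a set $X$ of edges with the subgraph it forms. Its vertex set is $V(X)$, and its \emph{boundary} is $\partial X=V(X)\cap V(E-X)$.

In a \emph{$\Gamma$-gain graph} $G$, each direction of each link has a \emph{gain} in $\Gamma$, and opposite directions have inverse gains. The gain of a walk is the product of the gains along it. \emph{Switching} by $\eta:V(G)\to\Gamma$ changes the gain $\gamma$ of a link from $u$ to $v$ into $\eta(u)^{-1}\gamma\eta(v)$. A subgraph is \emph{balanced} if it has no half-edge and all its cycles have gain $1$. Let $b(X)$ count the balanced components of $X$. The \emph{frame matroid} $M[G]$ has rank function
\[
r(X)=|V(X)|-b(X),
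\]
and $G$ is a \emph{representation} of it. Balanced sets are graphic.

The class $\FG$ is minor-closed \cite{Zas} and closed under direct sums. It is also closed under $2$-sums with graphic matroids. Indeed, a link of gain $1$ can be replaced by a two-terminal graph with all gains $1$. So can a half-edge, if we delete one terminal and keep its edges as half-edges. Hence every excluded minor for $\FG$ is nonseparable, simple, cosimple, and nongraphic.

The following facts can be read off from the rank formula.

\begin{lemma}\label{lem:basic}
Let $G$ be a gain graph.
\begin{enumerate}
\item $\lambda(X)\le|\partial X|$ for all $X$.
\item A nonseparable set $X$ is connected. If it is also unbalanced, then $r(X)=|V(X)|$.
\item A balanced connected set with at most one boundary vertex is a separator of $M[G]$.
\item The edges at a nonisolated vertex contain a cocircuit.
\end{enumerate}
\end{lemma}

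A representation is \emph{tidy} if each of its components is nonseparable. Every member of $\FG$ has a tidy representation.

\subsection{States}

For a set $U$ of vertices, let $Q(U)$ be the gain graph with a half-edge at each vertex of $U$, and one link of each gain between each two vertices of $U$. Its frame matroid is a Dowling geometry, and in particular is simple.

\begin{definition}
The \emph{state} $\sigma_U(X)$ of $X\subseteq E(G)$ on $U$ is the set of edges of $Q(U)$ that $X$ spans once $Q(U)$ is added to $G$. A \emph{point} is a minimal set whose state has rank one.
\end{definition}

The state of a point is a single edge. The points whose states are links are the paths between two vertices of $U$ with no interior vertex in $U$.

\begin{lemma}\label{lem:state}
The state of $X$ is spanned by the states of the points in $X$. If $X$ is partitioned into $X_1,\dots,X_n$, and $U$ contains every vertex meeting two of the $X_i$, then $\sigma_U(X)$ is spanned by the $\sigma_U(X_i)$, and
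\[
\sum_i r(X_i)-r(X)=\sum_i r(\sigma_U(X_i))-r(\sigma_U(X)).
\]
\end{lemma}

\begin{proof}
Cut $X$ into pieces at the vertices of $U$. A balanced piece contributes the links given by its paths between vertices of $U$. An unbalanced piece that meets $U$ contributes these links as well. It also contains a connected unbalanced set meeting $U$ just once, and this contributes a half-edge. These edges span $\sigma_U(X)$, and each is the state of a point inside one piece. For the equation, note that $r(X)-r(\sigma_U(X))$ equals $|V(X)-U|$ minus the number of balanced components missing $U$. This quantity is additive over the $X_i$.
\end{proof}

We will use two known results on $3$-connected graphs.

\begin{theorem}[Neudauer and Slilaty \cite{NS}]\label{thm:NS}
There is an integer $n_0=n_0(\Gamma)$ such that, on any simple $3$-connected graph, the $\Gamma$-gain functions with a prescribed set of balanced cycles fall into at most $n_0$ switching classes.
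\end{theorem}

(Counting up to automorphisms of $\Gamma$ as well changes only the constant.)

\begin{lemma}[Jaeger \cite{Jae}]\label{lem:trees}
A $3$-edge-connected graph has three spanning trees with no edge common to all three.
\end{lemma}

\section{Connectivity and chains}\label{sec:conn}

\subsection{Boundaries}

A set with small connectivity can have a large boundary, but only for one reason. For $3$-connected frame matroids, compare \cite{FMN2}.

\begin{lemma}\label{lem:string}
Let $G$ be tidy, and suppose $\lambda(X)\le k$ and $|\partial X|>4kd$. Then there are distinct balanced components $D_1,\dots,D_d$, alternately of $X$ and of $E-X$, each having exactly two boundary vertices and sharing a vertex with the next.
\end{lemma}

\begin{proof}
Form a graph whose nodes are the components of $X$ and of $E-X$ that meet $\partial X$, and whose edges are the vertices in $\partial X$. By Lemma \ref{lem:basic}(iii), balanced nodes have degree at least two. Call the balanced nodes of degree two \emph{thin}. Give each node half its degree as weight, less $1$ if it is balanced. By the rank formula the total weight is at most $k$. Thin nodes have weight $0$, and any other node has weight at least a sixth of its degree.

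So the edges split into at most $3k$ paths (possibly closed) with thin interior nodes, and some cycles of thin nodes. Each such cycle is a component of $M[G]$ meeting both $X$ and $E-X$, so there are at most $k$ of them. One of these paths or cycles has more than $d$ edges.
\end{proof}

The sets $D_1\cup\dots\cup D_j$ form a $2$-chain, which gives the following.

\begin{corollary}\label{cor:bdry}
If $G$ is tidy and $M[G]$ is $w$-shallow, then $|\partial X|\le 4w(2)\lambda(X)$ for all $X$.
\end{corollary}

\begin{lemma}\label{lem:intact}
Let $M$ be an excluded minor for $\FG$, let $G$ be a tidy representation of a proper minor $N$, and suppose $\lambda_N(B)=\lambda_M(B)$ for some $B\subseteq E(N)$.
\begin{enumerate}
\item No cocircuit of $N$ of size at most two lies in $B$.
\item A nonempty balanced connected $X\subseteq B$ with $|\partial X|\le2$ is a single edge, and $|\partial X|=2$.
\item $|\partial X|\le16\lambda_M(X)$ for all $X\subseteq B$.
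\end{enumerate}
\end{lemma}

\begin{proof}
Since $\lambda(B)=r(B)+r^*(B)-|B|$, we have $N|B=M|B$ and $N^*|B=M^*|B$. This gives (i), and shows that $\lambda_N$ and $\lambda_M$ agree on subsets of $B$.

In (ii), $X$ is not a separator, so $\partial X=\{u,v\}$ for distinct $u,v$, and $\lambda(X)=1$. By Lemma \ref{lem:state}, the restriction and the contraction of $N$ to $X$ are the cycle matroids of $X$ and of $X$ with $u,v$ identified. The same then holds for $M$. If $|X|\ge2$, it follows that $M$ is the $2$-sum of a graphic matroid and a proper minor, which is impossible.

If (iii) fails, then Lemma \ref{lem:string} applies with $d=4$. By (ii), some $D_j$ and $D_{j+2}$ are single edges of $X$. Deleting both cuts off the balanced set $D_{j+1}$ and lowers the rank, contrary to (i).
\end{proof}

\subsection{Chains in excluded minors}

Over finite fields, Theorem \ref{thm:shallow} goes back to Geelen and Whittle \cite{GW} and Ben-David and Geelen \cite{BG}. We follow their outline. The extra work is to show that one set links the separations in two unrelated graphs.

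\begin{proof}[Proof of Theorem \ref{thm:shallow}]
Suppose an excluded minor $M$ has a very long $k$-chain. Divide it into many long blocks. If each block has a set of connectivity below $k$ between its first and last terms, then there is a long $(k-1)$-chain. So by induction we may assume that the chain $A_1\subset\dots\subset A_n$ satisfies $\lambda(A_i)=k$, and
\begin{equation}\label{eq:linked}
\lambda(X)\ge k\quad\text{whenever }A_1\subseteq X\subseteq A_n.
\end{equation}
Put $B_i=E(M)-A_i$. We pass to long subchains freely.

A simple member of $\FG$ of rank at most $k$ has bounded size. A cosimple member of corank at most $k$ has at most $3k$ elements, by Lemma \ref{lem:basic}(iv). So $A_1\cap\cl(B_1)$ and $A_1\cap\cl^*(B_1)$ have bounded size, and after discarding the first few terms we can pick $e\in A_1$ in neither set. Then $B_1$ has connectivity $k$ in $M\del e$ and in $M/e$.

Fix tidy representations of these two minors. In the next two claims $G$ is either of them, and $e$ is omitted from all sets. Lemma \ref{lem:intact} applies to $B_1$, so \eqref{eq:linked} holds in $M[G]$, and $|\partial A_i|\le16k$.

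\begin{claim}\label{cl:old}
We may assume that $b(A_i)$ and $b(B_i)$ do not depend on $i$, that all balanced components of each $A_i$ meet $A_1$, and that all balanced components of each $B_i$ meet $B_n$.
\end{claim}

\begin{subproof}
For $i<j$, count the balanced components of $A_j$ that meet $A_i$, and those of $B_i$ that meet $B_j$. No balanced component of $G$ lies in $B_1$. So the first count is between $b(G)$ and $b(G)+16k$, and the second is at most $16k$. By Ramsey's Theorem we may assume both are constant.

Let $A_2\subseteq X\subseteq A_{n-1}$. Call a balanced component of $X$ \emph{small} if it misses $A_1$, and one of $E-X$ \emph{small} if it misses $B_n$. Let $s(X)$ be the total number of small components. On each side, the number of other balanced components is monotone in $X$, and therefore constant. Hence
\[
\lambda(X)=|\partial X|-s(X)+\text{constant}.
\]
Let $3\le i\le n-2$. As our counts are constant, the small components of $A_i$ miss $A_{i-1}$, and those of $B_i$ miss $B_{i+1}$. Let $K$ and $K'$ be their respective unions. Applying \eqref{eq:linked} to $A_i-K$ and $A_i\cup K'$ gives $|\partial K|\le s(A_i)$ and $|\partial K'|\le s(A_i)$. By Lemma \ref{lem:intact}(ii), each small component has at least two boundary vertices. So each has exactly two, and is a single edge.

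Two of these edges cannot share a vertex, by Lemmas \ref{lem:basic}(iv) and \ref{lem:intact}(i). Moving one of them to the other side would therefore lower $|\partial A_i|$ by two and $s(A_i)$ by at most one, contrary to \eqref{eq:linked}. So $s(A_i)=0$. The subchain $A_3,\dots,A_{n-2}$ is as required.
\end{subproof}

In particular, $p=|\partial A_i|$ does not depend on $i$. Tutte's Linking Theorem \cite{Tut65} and \eqref{eq:linked} give a partition $(C,D)$ of $A_n-A_1$ with $\lambda_{M/C\del D}(A_1)=k$. We may take $C$ independent and $D$ coindependent. For $i<j$, let $C_{ij}$ and $D_{ij}$ be their intersections with $A_j-A_i$, and let $M_{ij}=M/C_{ij}\del D_{ij}$. Then
\[
r(A_i\cup C_{ij})+r(B_j\cup C_{ij})-|C_{ij}|-r(M)=\lambda_{M_{ij}}(A_i)=k.
\]
Comparing this with $\lambda(A_i)=k$ and $\lambda(A_j)=k$ yields
\begin{equation}\label{eq:C}
\begin{aligned}
r(A_i\cup C_{ij})&=r(A_i)+|C_{ij}|=r(A_j),\\
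r(B_j\cup C_{ij})&=r(B_j)+|C_{ij}|=r(B_i).
\end{aligned}
\end{equation}
By the choice of $e$, these equations also hold in $M[G]$.

\begin{claim}\label{cl:transport}
There is an isomorphism from the Dowling geometry on $\partial A_i$ to that on $\partial A_j$ which takes the state of each $X\subseteq A_i$ to the state of $X\cup C_{ij}$.
\end{claim}

\begin{subproof}
Consider the graph with vertex set $V^*=V(A_j)\cap V(B_i)$ and edge set $C_{ij}$. By \eqref{eq:C} and Claim \ref{cl:old}, $|C_{ij}|=|V^*|-p$. As $C_{ij}$ is independent, exactly $p$ components are trees, counting isolated vertices.

Since $A_i\cup C_{ij}$ spans $A_j$, the balanced components of the graph $(V(A_j),A_i\cup C_{ij})$ have the same vertex sets as those of $A_j$. These all meet $V(A_i)$, so each tree meets $\partial A_i$. Likewise each tree meets $\partial A_j$. So each tree contains exactly one vertex from each boundary. The paths in the trees, with their gains, define the isomorphism.
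\end{subproof}

Number the vertices of each boundary. For $X\subseteq A_i$, let $\alpha_i(X)$ record whether $e\in X$, and the state of $X-e$ on $\partial A_i$. Here we use the representation of $M/e$ if $e\in X$, and that of $M\del e$ otherwise. By Lemma \ref{lem:state}, $\alpha_i(X)$ determines $\sqcap_M(X,Y)$ for all $Y\subseteq B_i$.

Choose a tidy representation $R_{ij}$ of $M_{ij}$. In it $A_i$ has at most $16k$ boundary vertices, by Lemma \ref{lem:intact}. Number them, and let $\tau_{ij}$ denote states on them. Colour the pair $ij$ by the size of this boundary and the set
\[
\{(\alpha_i(X),\ \alpha_j(X\cup C_{ij}),\ \tau_{ij}(X)) : X\subseteq A_i\}.
\]
There are boundedly many colours, so some triple $h<i<j$ is monochromatic. By Claim \ref{cl:transport}, the first two coordinates of its colour define an injective map of a finite set to itself. Since $C_{hj}=C_{hi}\cup C_{ij}$, this map is idempotent. So it is the identity.

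Let $R$ be obtained by gluing $R_{ij}|A_i$ to $R_{hi}|B_i$ along their numbered boundaries. Then $M[R]$ agrees with $M$ on $A_i$ and on $B_i$. Let $X\subseteq A_i$ and $Y\subseteq B_i$. There is an $X'\subseteq A_h$ with $\tau_{hi}(X')=\tau_{ij}(X)$ and $\alpha_i(X'\cup C_{hi})=\alpha_h(X')=\alpha_i(X)$. Using \eqref{eq:C} for the second step,
\[
\sqcap_{M[R]}(X,Y)=\sqcap_{M_{hi}}(X',Y)=\sqcap_M(X'\cup C_{hi},Y)=\sqcap_M(X,Y).
\]
So $R$ represents $M$, a contradiction.
\end{proof}

\section{Linkages}\label{sec:link}

In this section $L$ is a linkage of at most $k$ paths in a $\Delta$-gain graph $G$, and $c=k|\Delta|$. All bounds may depend on $k$ and $\Delta$. Switching preserves equivalence, so we may assume that the edges of $L$ have gain $1$ whenever this is convenient.

\subsection{Bundles}

A \emph{bridge} is a link outside $L$ with both ends on $L$, or a component of $G-V(L)$ together with the links joining it to $L$. Its vertices on $L$ are its \emph{attachments}. A \emph{rung} is a path in a bridge that meets $L$ exactly in its two ends.

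\begin{definition}
An \emph{$(r,n)$-array} consists of $r$ disjoint subpaths of $L$, the \emph{rows}. Each row is given a direction, from left to right, and is cut into $n$ consecutive subpaths, its \emph{cells}. The $j$th cells of all rows form the $j$th \emph{slice}. A \emph{window} is a set of consecutive slices.

An \emph{$(r,n)$-bundle} is an $(r,n)$-array together with a tree $T$ on the set of rows and, for each $ab\in E(T)$ and each $j$, a rung between the $j$th cells of $a$ and $b$. These rungs must lie in distinct bridges.
\end{definition}

We can \emph{coarsen} a bundle by merging consecutive slices and forgetting surplus rungs. A tree \emph{has a siding} if it has a vertex of degree at least $2c+1$, or a vertex at which three otherwise disjoint paths of lengths $2c$, $2c$, and $1$ start. We will route paths through a bundle by sliding pebbles on $T$, in the manner of \cite{KMS}.

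\begin{lemma}\label{lem:clear}
For all $r,m$ there is an $h$ such that the following holds for every $(r,n)$-bundle with $n\ge h$. Some linkage equivalent to $L$ avoids $m$ cells of the first row, provided that
\begin{enumerate}
\item some bridge has attachments in $h$ slices, or
\item $T$ has a siding.
\end{enumerate}
\end{lemma}

\begin{proof}
Let the edges of $L$ have gain $1$. In case (i), take a tree in the bridge with the attachments as leaves, and compare the gains of the paths from a fixed root. By the pigeonhole principle there are a row $a_1$ and $2r+m$ slices with three properties. None of their rungs lies in the bridge. For each edge of $T$, their rungs have equal gains. The bridge joins the $a_1$-cells of the first and last of them by a path of gain $1$.

Divert row $a_1$ through this path. Let $a_1,a_2,\dots$ be the path in $T$ to the first row. Divert $a_2$ onto the vacated part of $a_1$, using the rungs of the second and the second-to-last chosen slices, and continue in this way. At each step the gains of the two rungs cancel. In the end at least $m$ cells of the first row are vacant.

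In case (ii), coarsen so that the rungs for each edge of $T$ have equal gains. Then switch so that all edges of the bundle have gain $1$. Deleting the edges and interior vertices of the rows cuts $L$ into \emph{bands}. The gain of a path of $L$ is the product of the gains of its bands. Whenever two proper initial products are equal, discard the bands between them. It then remains to join at most $c$ pairs of row ends by disjoint paths in the bundle. Any such paths will do.

Put a labelled pebble on each row whose left end is to be joined. A pebble traces a path along its row, and in each slice one pebble may use a rung to move to an adjacent empty row. Such moves are reversible, and they can bring the pebbles to any set of rows of the right size. A siding lets us permute up to $2c$ pebbles arbitrarily. In a star we use the spare leaf. In the other case we line the pebbles up on one long path, and exchange two neighbours by parking one on the short path while the other passes.

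Bring together each pair of pebbles whose left ends are to be joined, and join them by a rung. Do the same for pairs of right ends, working from the right. Move the remaining pebbles off the first row, wait for $m$ slices, and move them to their destinations. The number of moves is bounded in terms of $r$.
\end{proof}

A \emph{bypass} for a window of an array is a set of $r$ disjoint paths from the left ends to the right ends of its rows, meeting $L$ only inside the window.

\begin{lemma}\label{lem:pump}
Suppose $r!\,|\Delta|^r$ disjoint windows have pairwise disjoint bypasses. Then substituting some nonempty set of these bypasses into $L$ gives an equivalent linkage.
\end{lemma}

\begin{proof}
Let the edges of $L$ have gain $1$. Each bypass defines an element of the wreath product of $\Delta$ with the symmetric group on the rows. Some nonempty run of consecutive elements has product $1$.
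\end{proof}

\subsection{Grids}

We now deal with bundles whose tree is a path. A \emph{diagram of order $N$} is the union of a linkage $L$ and a grid with $N$ horizontal paths, the \emph{strands}, and $8c+8$ columns. The grid edges have gain $1$, and $L$ meets the grid exactly in the strands. As before, the strands cut $L$ into bands.

Draw the grid in a disc with the strand ends on the boundary. A \emph{solution} is a noncrossing set of disjoint pairs of strand ends such that links of gain $1$ joining these pairs, together with some of the bands, form a linkage equivalent to $L$. The strands give the \emph{trivial} solution.

\begin{lemma}\label{lem:diagram}
Every diagram of sufficiently large order has a nontrivial solution.
\end{lemma}

\begin{proof}
Call a diagram \emph{rigid} if it has only the trivial solution. In a rigid diagram no other linkage is equivalent to $L$. Indeed, an equivalent linkage defines a solution, by planarity, and $N$ disjoint paths across the grid must be the strands.

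If the band at a strand end $p$ leads to another strand end, call that end $\mu(p)$. Two ends are \emph{adjacent} if they lie on the same side of neighbouring strands. An adjacent pair $p,p'$ is \emph{smooth} if $\mu(p)$ and $\mu(p')$ exist, are adjacent, and $\mu(p)\ne p'$. Otherwise it is a \emph{break}.

\begin{claim}
For each $b$, the rigid diagrams with at most $b$ breaks have bounded order.
\end{claim}

\begin{subproof}
The breaks cut the two sides into at most $b+2$ intervals. Ends at which $\mu$ is undefined form intervals by themselves. The other intervals are paired up by $\mu$, which is monotone on each.

Take an infinite sequence of such diagrams with increasing orders. We may assume that they have the same pairing of intervals, with the same directions. We may also assume that the bands at the ends of the paths of $L$ have the same positions and gains, and that the paths have the same gains. Each pair of intervals carries a word over $\Delta$, listing the gains of its bands. By Higman's Lemma \cite{Hig}, there are two diagrams such that each word of the earlier is a subsequence of the corresponding word of the later. The trivial solution of the earlier diagram then gives a solution of the later one which omits some ends. So the later one is not rigid.
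\end{subproof}

\begin{claim}
Rigid diagrams have boundedly many breaks.
\end{claim}

\begin{subproof}
Suppose there are very many. For a break $p,p'$, list consecutive strands $S_{-4c},\dots,S_{4c+1}$ with $p\in S_0$ and $p'\in S_1$. Add the strands $U_0\ni\mu(p)$ and $U_1\ni\mu(p')$, and the two neighbours of each. This list is defined for all but boundedly many breaks, and each strand is on boundedly many lists. So there are many disjoint lists.

Order all strands along $L$. By Ramsey's Theorem we may assume that the path containing an entry depends only on its position in its list. We may also assume that the order of two entries depends only on their positions and on the order of their lists. Each position then gives a monotone sequence of strands. After discarding the first and last lists, two such sequences are either separated or interleaved in step. Each interleaving class spans a row. We obtain an array, with boundedly many rows, whose $j$th slice contains the $j$th list. The row of an entry depends only on its position.

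Every vertex is on $L$, so bypasses for different slices are disjoint. By Lemma \ref{lem:pump}, some slice other than the first and last has no bypass except its own cells. From now on consider only its listed strands. Write $S\sim S'$ if they are neighbours in the grid, and $S>S'$ if $S'$ precedes $S$ on a row.

There is no cyclic sequence of vertical edges $u_iv_i$ in this slice in which each $u_{i+1}$ strictly precedes $v_i$ on a row. For in a shortest such sequence the $v_i$ lie on distinct rows, and crossing from each $u_i$ to $v_i$ gives a new bypass. In particular, neighbouring strands are directed the same way across the grid. By using successively earlier columns we also obtain the following.
\begin{quote}
$(*)$ There is no cyclic sequence of strands whose steps are of the forms $\sim$ and $>$, with at least one step $>$.
\end{quote}
So the $S_i$ lie on distinct rows, which we number accordingly. By symmetry assume that $p$ and $p'$ are the later ends of $S_0$ and $S_1$. Then $U_0$ and $U_1$ are the next strands on rows $0$ and $1$.

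By $(*)$, the neighbours of $U_0$ lie on two different rows other than row $0$. Suppose one lies on a row $a\ne\pm1$. Every slice has vertical edges between rows $0$ and $a$, and between consecutively numbered rows. These adjacencies contain a tree with a siding at $0$. If $2\le a\le2c$, its long paths are $-1,\dots,-2c$ and $a,\dots,a+2c-1$, and its short path goes to $1$. The case $-2c\le a\le-2$ is symmetric, and otherwise the short path goes to $a$. Lemma \ref{lem:clear}(ii) now contradicts rigidity.

So $U_0$ has a neighbour $V_1$ on row $1$. Likewise $U_1$ has a neighbour $V_0$ on row $0$. The sequence $S_1\ge V_1\sim U_0>S_0\sim S_1$ would violate $(*)$, so $V_1\ge U_1$. Likewise $V_0\ge U_0$. The sequence $V_1>U_1\sim V_0\ge U_0\sim V_1$ would also violate $(*)$, so $V_1=U_1$. Thus $U_0\sim U_1$, and their earlier ends $\mu(p)$ and $\mu(p')$ are adjacent. The pair $p,p'$ is smooth, a contradiction.
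\end{subproof}

The lemma follows from the two claims.
\end{proof}

\begin{corollary}\label{cor:rows}
There is an $r_0$ such that, for every $m$ and every bundle with $r_0$ rows and sufficiently many slices, some linkage equivalent to $L$ avoids $m$ cells of the first row.
\end{corollary}

\begin{proof}
Let $N$ be large enough for Lemma \ref{lem:diagram}. If $r_0$ is large, then $T$ has a siding or a path on $N$ vertices starting at the first row. In the first case use Lemma \ref{lem:clear}. In the second, keep only these $N$ rows. Coarsen and switch so that all edges of the bundle have gain $1$. Replacing the bundle by a grid gives a diagram. Take a nontrivial solution. It has fewer than $N$ pairs joining the two sides.

We realize this solution with pebbles. Pairs of left ends are joined first, innermost pairs before the others, and likewise on the right. The remaining pebbles are in the same order on both sides. There are fewer than $N$ of them, so they can keep off the first row for $m$ slices.
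\end{proof}

\subsection{Growing a bundle}

Suppose some disjoint subpaths of $L$ are \emph{marked}, and each contains a \emph{target} vertex. A bundle is \emph{marked} if every cell of its first row contains a marked subpath.

\begin{lemma}\label{lem:grow}
For all $r,m,n'$ there are $n,K$ with the following property. Suppose any two marked subpaths are joined by $K$ disjoint paths, and there is a marked $(r,n)$-bundle. Then there is a marked $(r+1,n')$-bundle, or some linkage equivalent to $L$ avoids $m$ targets.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:clear}(i), we may assume that each bridge attaches to fewer than $h$ slices. Let $q$ be large in terms of $r,h,n'$, and let $K=2r+q$. For a window $W$, form a bipartite graph between the slices of $W$ and the vertices of $L$ outside $W$. A slice and a vertex are adjacent if some bridge attaches to both.

Suppose this graph has a matching of size $q$. At least $q/h$ of its edges come from distinct bridges. Many of those attach to the same row, and have their outside vertices in monotone order along one component of $L-W$. Choose $n'$ of these bridges, with slices far apart. Each contains at most one old rung. So we can coarsen $W$ to $n'$ slices, each containing one chosen slice, without retaining an old rung in a chosen bridge. The subpath through the outside vertices is a new row, and we are done.

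By K\"onig's Theorem we may therefore assume that each of these bipartite graphs has a vertex cover of size less than $q$.

\begin{claim}
Every window $W$ of $q(4r+1)$ slices has a bypass avoiding one of its targets.
\end{claim}

\begin{subproof}
Suppose not. Let $G_W$ consist of the rows within $W$ and the bridges attached to $W$, less the vertices of $L$ outside $W$. Let $x_j$ be a target in the first row and the $j$th slice of $W$. By Menger's Theorem, some set $S_j\ni x_j$ of $r$ vertices separates the left ends from the right ends in $G_W$. It has one vertex on each row. For rows adjacent in $T$, these vertices lie in equal or consecutive slices, since otherwise a rung would avoid the cut. So $S_j$ lies within $r-1$ slices of slice $j$.

Choose $j$ so that slices $j-2r,\dots,j+2r$ are in $W$ and not in the cover. Let $Z$ be the set of vertices of $L$ in the cover, and $U$ the set of row vertices strictly between $S_{j-r}$ and $S_{j+r}$. Consider a path that starts in $U$ and avoids $S_{j-r}\cup S_{j+r}\cup Z$. Its next vertex on $L$ lies in $W$, because of the cover, and hence in $U$, because of the two cuts. So fewer than $K$ vertices separate slice $j$ from the marked subpaths outside $W$, a contradiction.
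\end{subproof}

Take many disjoint windows with such bypasses. Suppose the bypass for $W$ meets those for $hq$ later windows. Then there are $q$ distinct bridges, attached to distinct later windows, which the bypass for $W$ enters from distinct vertices of $W$. This gives a matching of size $q$ for the window of all slices after $W$, a contradiction. So a greedy choice yields many pairwise disjoint bypasses. Apply Lemma \ref{lem:pump} to $m$ consecutive groups of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:link}]
Iterating Lemma \ref{lem:grow} up to $r_0$ rows and using Corollary \ref{cor:rows}, we obtain the following. For each $m$ there are $n_1,K$ such that, if one path of $L$ has $n_1$ marked subpaths, pairwise joined by $K$ disjoint paths, then an equivalent linkage avoids $m$ targets.

We show that, given sufficiently many $W_i$ that meet $L$ in exactly $a\ge1$ vertices, some equivalent linkage meets $m$ of them in fewer than $a$ vertices. The theorem then follows by induction on $a\le s$.

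Choose $x_i\in W_i\cap V(L)$. We may assume that the $x_i$ lie in order on one path $P$. Colour each quadruple $h<i<j<l$ according to whether $P[x_h,x_i]$ and $P[x_j,x_l]$ are joined by $K'=K+sn_1$ disjoint paths. Pass to a long monochromatic subsequence $x_1,\dots,x_t$.

Suppose the paths do not exist. For $1<j<t-1$, consider the edge sets that contain $P[x_1,x_j]$ and have no edge of $P[x_{j+1},x_t]$. Among those with smallest boundary, let $A_j$ be minimal. By Menger's Theorem $|\partial A_j|<K'$, and by submodularity $A_j\subseteq A_{j+1}$. Every second term then forms a long $K'$-chain, which is impossible.

So the paths exist. Mark $n_1$ of the subpaths $P[x_{2j-1},x_{2j}]$, with targets $x_{2j}$. Delete from $G$ the vertices of the corresponding sets $W_{2j}-V(L)$. The marked subpaths are still pairwise joined by $K$ disjoint paths. An equivalent linkage in this subgraph avoiding $m$ targets is as required.
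\end{proof}

\section{Skeletons and incriminating sets}\label{sec:skel}

Until the end of Section \ref{sec:proof} we assume that $\FG$ has infinitely many excluded minors. To avoid a long hierarchy of constants, we let $M$ be a nonprincipal ultraproduct of a sequence of distinct excluded minors; see \cite{Gol}. Graphs, representations, and the sets whose rank or boundary we take are internal. \emph{Finite} means of ordinary finite size. By \L o\'s's Theorem, results on finite matroids and graphs apply to these objects. We also use \emph{overspill}: an internal integer-valued function with only finite values has a finite bound. Sequences $X_1,X_2,\dots$ are indexed by the ordinary positive integers.

An object is \emph{shallow} if, for a single $w$, almost all its factors are $w$-shallow. It then has no infinite $k$-chain with $k$ finite. By Theorem \ref{thm:shallow}, $M$ is shallow. So are its single-element deletions and contractions, and their representations. A shallow graph stays shallow when we delete finitely many vertices, or an edge set with finite boundary.

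By the Sunflower Lemma, an infinite sequence of sets of bounded size has an infinite subsequence in which all pairs have the same intersection, the \emph{kernel}. Apply this to the ends of edges in a simple graph. It shows that, among infinitely many disjoint edge sets of bounded size, infinitely many are covered by disjoint vertex sets of bounded size.

\subsection{The skeleton}

We first recall how to add an ear. Let $X$ be a nonempty nonseparable set in a nonseparable matroid, and let $x\notin X$. Some circuit $C\ni x$ meets $X$ and is such that $C-X$ is a circuit after contracting $X$. Then $X\cup C$ is nonseparable, its nullity exceeds that of $X$ by one, and the elements of $C-X$ are in series in it.

The excluded minors for graphic matroids have corank at most $5$ \cite{Tut59}. So every nongraphic matroid has a nonseparable nongraphic set of nullity at most $5$. The corank of $M$ is infinite, since otherwise $\lambda_M$ would be bounded. Add ears to such a set until all of $M$ is reached. As $M$ is cosimple, the last ear is a single element $e_0$. Thus $M\del e_0$ is nonseparable and nongraphic. Fix a representation $G$ of it.

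\begin{lemma}\label{lem:skeleton}
There are an infinite, shallow, simple, $3$-connected graph $H$ with $V(H)\subseteq V(G)$, a finite $c_0$, and a partition of $E(G)$ into \emph{parts} $E_t$, $t\in E(H)$, such that
\begin{enumerate}
\item $\partial E_t$ consists of the ends of $t$, and $E_t$ contains a path between them;
\item all but at most two parts have at most $c_0$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Root the block tree of $G$, counting half-edges as blocks. As $G$ is shallow, the tree has finite height, and each cut vertex has finitely many children. Take a lowest node whose subtree carries infinitely many edges. It is an infinite block, and all but at most one of the pieces hanging from it are finite. Assign each hanging piece to an incident edge of the block.

Now use Tutte's decomposition of this block into cycles, bonds, and $3$-connected components \cite{Tut66}. Again the tree has finite height, and the cycles and bonds are finite. So a lowest node carrying infinitely many edges is an infinite $3$-connected component $H$. Let $E_t$ be what $t$ stands for, together with the pieces assigned to it. Chains in $H$ lift to chains in $G$. At most two parts are infinite, and overspill gives $c_0$.
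\end{proof}

A \emph{traverse} of $E_t$ is a path of $G$ in $E_t$ joining the ends of $t$. For a subgraph $F$ of $H$, let $E_F$ be the union of its parts, and $P_F$ the union of all their traverses.

\begin{lemma}\label{lem:separable}
Let $F$ be a $2$-connected subgraph of $H$ such that $E_F$ is separable. Then every nonseparable subset of $E_F$ meeting two vertices of $H$ is balanced, and $P_{F-x}$ is balanced for some vertex $x$.
\end{lemma}

\begin{proof}
We may assume that the connected graph $E_F$ is unbalanced. Work inside it. There is a nontrivial partition $(X,Y)$ with $|\partial X|=b(X)+b(Y)$.

Suppose every balanced component of $X$ or $Y$ has at least two boundary vertices. Then all components are balanced, each has exactly two boundary vertices, and they are arranged in a cycle. So every nonseparable set is balanced, and deleting a boundary vertex $y$ leaves a balanced graph. Let $x=y$ if $y\in V(H)$. Otherwise let $x$ be an end of the part containing $y$.

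In the remaining case some balanced component $D$ has a single boundary vertex $y$, and so is a separator. Any choice of one traverse for each edge of $F$ gives a $2$-connected graph. This graph lies in $D$ or has no edge in $D$. In the latter case $D$ has no vertex of $H$ except possibly $y$, so $D$ is a separator of $M\del e_0$, which is impossible. Hence $P_F\subseteq D$. A nonseparable set meeting two vertices of $H$ has an edge in $D$, and so lies in $D$.
\end{proof}

\subsection{Moving an incriminating set}

Following \cite{MWZ}, we say that a set \emph{incriminates} a gain graph $R$ on $E(M)$ if its ranks in $M$ and in $M[R]$ differ. A minimal incriminating set is a circuit of one of the two matroids. We want to reroute it in two gain graphs at once. For this, both must resemble $H$.

\begin{definition}\label{def:aligned}
Let $F\subseteq E(H)$. A gain graph $R$ containing $E_F$ is \emph{aligned} with $F$ if there are finite \emph{exceptional} sets $Z_R\subseteq V(H)$ and $Y_R\subseteq V(R)$, and an identification of the vertices in $V(F)-Z_R$ with distinct vertices of $R$ outside $Y_R$, such that in $R$
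\begin{enumerate}
\item each $v\in V(F)-Z_R$ meets only parts $E_t$ with $t\in F$ incident with $v$;
\item any other vertex outside $Y_R$ that meets a part $E_t$, $t\in F$, meets no edge outside $E_t$;
\item if $t\in F$ has no end in $Z_R$, then the traverses of $E_t$ are exactly the paths in $E_t$ that join the ends of $t$ and avoid $Y_R$.
\end{enumerate}
\end{definition}

Alignment survives the removal of finitely many edges from $F$: we make their ends exceptional.

\begin{lemma}\label{lem:reroute}
Let $R$ and $R'$ be aligned with a shallow subgraph $F$ of $H$. Let $I\subseteq E(R)\cap E(R')$ have at least two elements, and be nonseparable and of finite nullity in $M[R]$. Let $Z_0\subseteq V(H)$ be finite, and let $W_1,W_2,\dots\subseteq V(H)$ be disjoint sets of bounded size. Then for some $i$ there is a set $I'$ such that
\begin{enumerate}
\item $I'$ differs from $I$ only within $E_{F-Z_0}$;
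\item $I'$ misses $E_t$ for every $t\in F$ with an end in $W_i$;
\item in each of $R$ and $R'$, the sets $I$ and $I'$ are subdivisions of the same gain graph.
\end{enumerate}
\end{lemma}

Here a subdivision replaces links by paths of the same gain. It changes the frame matroid by series extensions, and so preserves nullity.

\begin{proof}
Consider $I$ in $R$. It is connected, each of its vertices meets at least two of its edges, and $|I|-|V(I)|$ is finite. So all degrees in $I$ are finite, and all but finitely many vertices meet exactly two edges, both links. Call the others \emph{branch} vertices, and designate one arbitrarily if there are none. Enlarge $Z_0$ to contain $Z_R$, $Z_{R'}$, and the ends of each $t\in F$ for which $I\cap E_t$ meets $Y_R$ or a branch vertex. It is still finite, so we may assume it misses all the $W_i$.

Suppose $t\in F$ has an end outside $Z_0$. Then $I\cap E_t$ is empty or is a path joining the ends of $t$. In the latter case call $t$ \emph{used}. If a used edge has no end in $Z_0$, then its path is a traverse. Only finitely many used edges meet $Z_0$. Hence the used edges, with the vertices of $Z_0$ deleted, form a linkage $L$ with finitely many paths. Every used edge not in $L$ joins $Z_0$ to an end of a path of $L$.

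Choose a traverse for each edge $t$ of $F-Z_0$, taking $I\cap E_t$ if $t$ is used. Label $t$ by the gains of this traverse in $R$ and in $R'$. Theorem \ref{thm:link}, with $\Delta=\Gamma\times\Gamma$, gives an equivalent linkage $L'$ in $F-Z_0$ avoiding some $W_i$. Replace the traverses along $L$ by those along $L'$. By Definition \ref{def:aligned}, in both $R$ and $R'$, the interior vertices of the old paths meet no other edge of $I$, and those of the new paths meet no other edge of the new set.
\end{proof}

Call $F$ \emph{rich} if $E_F$ contains a nonseparable nongraphic set that meets two vertices of $H$ in $G$. The graph $H$ itself is rich.

\begin{corollary}\label{cor:rich}
If $F$ is rich and shallow, and $W_1,W_2,\dots$ are disjoint vertex sets of bounded size, then some $F-W_i$ is rich.
\end{corollary}

\begin{proof}
By adding two ears to a set of nullity at most $5$, we find a witness $I$ of nullity at most $7$. Apply Lemma \ref{lem:reroute} with $R=R'=G|E_F$, and with the two vertices in $Z_0$.
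\end{proof}

\section{Representations of single-element deletions}\label{sec:stab}

Choose, internally, a tidy representation $R_f$ of $M\del f$ for each element $f$.

\begin{definition}
Two gain graphs containing $E_F$ \emph{agree} on $F$ if, after switching and renaming the vertices of one of them, the following holds for each $t\in F$. The part $E_t$ has the same boundary in both, and each subset of $E_t$ has the same state on that boundary in both.
\end{definition}

In a tidy representation, every boundary vertex of $E_t$ is an end of an edge in the state of $E_t$, by Lemma \ref{lem:basic}(iii). So, by Lemma \ref{lem:state}, it is enough to compare the states of points.

\begin{theorem}\label{thm:stab}
There is an infinite set $A\subseteq E(H)$, with finite boundary and finite parts, such that the following holds. Every infinite subset of $E_A$ contains distinct elements $f,g$ for which $R_f$ and $R_g$ are aligned with, and agree on, a cofinite subset of $A$.
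\end{theorem}

The proof has three stages. First we delete many parts at once and retain a $3$-connected skeleton. Next we recognize almost all vertices of this skeleton from the matroid. This adapts the use of nonseparating cocircuits in \cite{Sli,DF}. Finally we show that only boundedly many choices remain for the states.

\begin{proof}
By Corollary \ref{cor:rich}, there is a finite set $Z$ such that $H-v$ is rich for all $v\notin Z$. We are in the \emph{balanced case} if $P_{H-Z'}$ is balanced in $G$ for some finite $Z'$. In that case enlarge $Z$ so that $P_{H-Z}$ is balanced.

Let $m$ be finite but large in terms of $|\Gamma|$, $n_0$, $c_0$, and $|Z|$, and put $k=4m+2|Z|$. Consider the infinite sets of edges of $H$ with at most $k$ boundary vertices, all of whose parts have at most $c_0$ edges. Such sets exist, by Lemma \ref{lem:skeleton}(ii). As $H$ is shallow, there is an inclusionwise minimal one, $A$. (This choice is in the spirit of the reduction to unbreakable graphs in \cite{LRSZ}.) Since $|\partial(A\cap X)|+|\partial(A-X)|\le|\partial A|+2|\partial X|$,
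\begin{equation}\label{eq:unbreak}
\text{if $|\partial X|\le k/2$, then $A\cap X$ or $A-X$ is finite.}
\end{equation}

Let an infinite subset of $E_A$ be given. Choose disjoint $m$-element sets $S_1,S_2,\dots\subseteq A$, all of whose parts meet it.

\begin{claim}\label{cl:core}
For some $S=S_i$, the graph $H\del S$ contains a subdivision of a simple $3$-connected graph $H^\circ$ such that
\begin{enumerate}
\item $Z\subseteq V(H^\circ)$, and all but finitely many edges of $H$ are unsubdivided edges of $H^\circ$;
\item for each $v\notin Z$, the unsubdivided edges of $H^\circ-v$ form a rich graph;
\item one component $C$ of $H^\circ-Z$ meets all but finitely many edges of $A$.
\end{enumerate}
\end{claim}

\begin{subproof}
Two given vertices are joined by three internally disjoint paths in $H\del S_i$, for all but finitely many $i$. To see this, take three such paths in $H$, and apply Theorem \ref{thm:link} to their interiors, with the trivial group and with disjoint vertex sets covering the $S_i$.

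Fix a finite set $U$ of at least four vertices, containing $\partial A$, $Z$, and both ends of some edge $t_0\in A$. After discarding finitely many $i$, we have $t_0\notin S_i$, and $U$ lies in a unique $3$-connected component $H_i$ of $H\del S_i$. There is a subdivision of $H_i$ in $H\del S_i$ that uses every edge with both ends in $V(H_i)$. Each component of $(H\del S_i)-V(H_i)$ has at most two neighbours in $H\del S_i$, and if it has two, then they are adjacent in $H_i$.

Since $H$ is $3$-connected, each of these components contains an end of an edge in $S_i$. It misses $\partial A$, so all edges meeting it are in $A$. Let $S_i^+$ consist of $S_i$ and the edges with an end outside $V(H_i)$. Then $S_i^+\subseteq A-t_0$ and $|\partial S_i^+|\le4m$. By the minimality of $A$ and overspill, the sets $S_i^+$ have bounded size. Each edge lies in only finitely many of them, as we see by adding its ends to $U$. So we may assume that they are disjoint, and are covered by disjoint vertex sets $W_i$ of bounded size. Every $H_i$ satisfies (i).

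Suppose that for each $i$ there is a $v_i\notin Z$ such that $(H\del S_i^+)-v_i$ is not rich. We may assume that the $v_i$ are all equal, or that the sets $W_i\cup v_i$ are disjoint. Corollary \ref{cor:rich}, applied to $H-v_1$ or to $H$ respectively, gives a contradiction. So some $H^\circ=H_i$ satisfies (ii).

For each component of $(H\del S)-Z$, take the edges of $H\del S$ that meet it. Any union of these sets has at most $k/2$ boundary vertices, so there are finitely many of them. By \eqref{eq:unbreak}, one contains all but finitely many edges of $A$. The vertices of $H^\circ$ in that component lie in one component of $H^\circ-Z$, which gives (iii).
\end{subproof}

For $t\in E(H^\circ)$, let $E_t$ be the union of the parts along the corresponding path. We extend the term \emph{traverse} and the notation $P_F$ accordingly. Let $E^\circ$ be the union of all these sets. Put $K_t=E^\circ-E_t$. For a vertex $v$, let $K_v$ be the union of the $E_t$ with $t$ not incident with $v$.

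Pick one of the given elements in each part of $S$, and let $R_1,\dots,R_m$ be the corresponding graphs $R_f$. Then $G|E^\circ$ and all $R_i|E^\circ$ represent $M|E^\circ$. Let $R=R_i|E^\circ$ for some $i$. Let $U_R$ be the set of its vertices meeting at least two of the $E_t$, and call the other vertices \emph{interior}. We take states on $U_R$ in $R$, and on $V(H^\circ)$ in $G|E^\circ$. A vertex $v$ of $H^\circ$ is \emph{regular} for $R$ if $K_v$ is nonseparable, and is unbalanced in both $G$ and $R$. By Claim \ref{cl:core}(ii) and Lemma \ref{lem:separable}, all vertices outside $Z$ are regular.

\begin{claim}\label{cl:match}
The regular vertices can be identified with distinct vertices of $U_R$ so that
\begin{enumerate}
\item in $R$, a regular vertex $v$ meets only sets $E_t$ with $t$ incident with $v$;
\item if $t$ has a regular end, then each subset of $E_t$ has states of equal rank in $G$ and $R$, so that $E_t$ has the same points in both, and the two states of a point have the same regular ends;
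\item only finitely many vertices of $U_R$ are left over, and none if all vertices are regular.
\end{enumerate}
\end{claim}

\begin{subproof}
Let $v$ be regular, and let $t$ be incident with $v$. The sets $K_v\subseteq K_t\subseteq E^\circ$ are unbalanced in both graphs, and nonseparable by Lemma \ref{lem:separable}. By Lemma \ref{lem:basic}(ii), each has equally many vertices in $G$ and in $R$. So $E_t$ has equally many interior vertices in both.

In $G|E^\circ$, the set $K_v$ misses exactly $v$ and the interior vertices of the sets $E_t$ at $v$. So in $R$ it misses the interior vertices of those sets, and exactly one vertex of $U_R$. Identify that vertex with $v$. This gives (i). Distinct regular vertices get distinct images, because $H^\circ$ is simple.

In both graphs, $K_t$ has the whole Dowling geometry as its state, and $K_v$ has the edges not incident with $v$. So by Lemma \ref{lem:state}, the state of $J\subseteq E_t$ has rank $\sqcap(J,K_t)$. If this rank is one, then $v$ is an end of the state exactly when $\sqcap(J,K_v)=0$. This gives (ii).

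Lemma \ref{lem:state} also gives
\[
|U_R|=\sum_t r(\sigma_{U_R}(E_t))-\sum_t r(E_t)+r(E^\circ),
\]
and the same formula in $G$ gives $|V(H^\circ)|$. The terms can differ only for the finitely many $t$ with no regular end. Their states have finite rank, by Corollary \ref{cor:bdry}. This gives (iii).
\end{subproof}

Suppose both ends of $t$ are regular. By (ii), the traverses of $E_t$ are the paths of $R$ in $E_t$ that join these ends and have no other vertex in $U_R$. In either graph, the union of these traverses is balanced exactly when its state has rank one. A cycle formed by traverses of distinct such sets $E_t$ is balanced exactly when it is dependent. Hence
\begin{equation}\label{eq:bal}
\text{if all vertices of $F\subseteq H^\circ$ are regular, then $P_F$ is balanced in $G$ exactly when it is so in $R$.}
\end{equation}

\begin{claim}\label{cl:aligned}
Each $R_i$ is aligned with a cofinite set $F\subseteq A$ whose parts have the same boundaries in $R_i$ as in $R=R_i|E^\circ$.
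\end{claim}

\begin{subproof}
By Corollary \ref{cor:bdry}, $E^\circ$ has finite boundary in $R_i$. Let $F$ consist of the edges $t\in A$ that are unsubdivided edges of $H^\circ$, have an end outside $Z$, and have no vertex of that boundary interior to $E_t$. As exceptional vertices of $R_i$, take the boundary of $E_F$, which is again finite, and the vertices of $U_R$ not identified with vertices outside $Z$. As exceptional vertices of $H$, take $Z$ and the vertices identified with these. The conditions of Definition \ref{def:aligned} follow from Claim \ref{cl:match}.
\end{subproof}

It remains to find two of the $R_i|E^\circ$ that, after switching and renaming, give the same states to the points in all but finitely many parts of $A$.

\begin{claim}
Outside the balanced case, there are two such graphs.
\end{claim}

\begin{subproof}
Suppose $v\in Z$ is not regular for some $R$. If $K_v$ is separable, or is balanced in $G$, then Lemma \ref{lem:separable} and Claim \ref{cl:core}(i) put us in the balanced case. If $K_v$ is balanced in $R$, then so is $P_{H^\circ-Z}$, and \eqref{eq:bal} has the same effect. So all vertices are regular, and $U_R=V(H^\circ)$ for each $R$. Only the gains of the traverses can depend on $i$.

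Put $q=2^{c_0}$. For each $t\in E(H^\circ)$ list traverses $J_t^1,\dots,J_t^q$, with repetition allowed, including all of them if $|E_t|\le c_0$. A choice of one traverse for each $t$ turns each $R_i$ into a gain function on $H^\circ$. Its balanced cycles do not depend on $i$. By Theorem \ref{thm:NS}, we can switch the $R_i$ so that the choice $(J_t^1)$ gives at most $n_0$ different functions.

Take three spanning trees as in Lemma \ref{lem:trees}. For each of these trees and each $l\le q$, choose $J_t^1$ on the tree and $J_t^l$ off it. Once the gains on the tree are fixed, at most $n_0|\Gamma|$ functions can result. Every listed traverse occurs in one of these $3q$ choices. Since $m>n_0(n_0|\Gamma|)^{3q}$, two of the $R_i$ give the same gain to every listed traverse.
\end{subproof}

\begin{claim}
In the balanced case, there are two such graphs.
\end{claim}

\begin{subproof}
By \eqref{eq:bal}, we can switch $G$ and each $R_i$ so that all traverses between vertices of $C$ have gain $1$. Consider a point in a set $E_t$, where $t$ meets $C$. The ends of its state that lie in $C$ are the same in all our graphs. If there are two, then the state is a link of gain $1$. Otherwise we give the point a \emph{label} in each graph. If there is no such end, the label is the state itself. If there is one, say $u$, the label is $\emptyset$ for a half-edge, and $(y,\gamma)$ for a link of gain $\gamma$ from $u$ to $y$.

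For points $J,J'$ in different sets $E_t$, we show that equality of labels does not depend on the graph. If neither has an end in $C$, then the labels are equal exactly when $\sqcap(J,J')=1$. Suppose each has one end in $C$. Join these ends by a path in $C$, and choose a traverse for each of its edges. The labels are equal exactly when the states of $J$, $J'$, and these traverses form a dependent family. The rank of that family is determined by $M$, by Lemma \ref{lem:state} and Claim \ref{cl:match}(ii). Here $J$ or $J'$ may share its set $E_t$ with a chosen traverse. In that case their two states are distinct, so they span the state of their union, which has rank at most two.

So if a label occurs in $G$ in infinitely many parts, then all points with that label have a common label in $R_i$. There are at most $1+|Z|(|\Gamma|+1)$ labels in $G$. Thus, outside finitely many parts, the labels in $R_i$ are a function of those in $G$. Up to renaming vertices outside $C$, the number of such functions is bounded in terms of $|Z|$ and $|\Gamma|$. Two of the $R_i$ have the same function, and Claim \ref{cl:core}(iii) completes the argument.
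\end{subproof}

Together with Claim \ref{cl:aligned}, the last two claims prove the theorem.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We now merge the representations into one candidate, and move an incriminating set into a minor on which the candidate is correct.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose the theorem fails. Let $M$ and $H$ be as in Section \ref{sec:skel}, and $A$ as in Theorem \ref{thm:stab}. By that theorem, for all but finitely many $f\in E_A$, the graph $R_f$ is aligned with a cofinite subset of $A$. Call these elements \emph{good}. Agreement on a cofinite subset of $A$ is an equivalence relation on the good elements. It has finitely many classes, again by Theorem \ref{thm:stab}. Choose a representative of each.

For good $f$, consider the least size of a set $X$ such that $R_f$ agrees with some representative on $A-X$. This is an internal function with finite values, so it is bounded. Hence there are a good element $g$, elements $f_1,f_2,\dots$ in distinct parts, and sets $X_i$ of bounded size, such that $R_i:=R_{f_i}$ agrees with $R_g$ on $A-X_i$. Switch and rename each $R_i$ accordingly.

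We may assume that the $X_i$ form a sunflower. Let $F$ be a cofinite subset of $A$ that misses the kernel and with which $R_g$ is aligned. Put $B=E(M)-E_F$, so that $\lambda(B)$ is finite. The sets $X_i\cap F$ are disjoint, and we may assume that all $f_i$ lie in $E_F$.

Let $Y_i$ be the set of vertices of $R_i$ that meet both $B$ and $E_{F-X_i}$. These are boundary vertices of parts on which $R_i$ and $R_g$ agree, so they are vertices of $R_g$. By Corollary \ref{cor:bdry} the $Y_i$ have bounded size. We may assume that they form a sunflower with kernel $Y$, and that no $Y_i-Y$ contains an exceptional vertex of $R_g$. Then each $y\in Y_i-Y$ is a vertex of $H$, and among the parts in $F-X_i$ it meets only those incident with $y$.

Passing to a subsequence once more, choose disjoint sets $W_i\subseteq V(H)$ of bounded size such that $W_i$ contains $Y_i-Y$ and covers $X_i\cap F$. Let $D_i$ be the union of the parts $E_t$ with $t\in F$ meeting $W_i$. Then $f_i\in D_i$, and in $R_i$ every vertex common to $B$ and $E_F-D_i$ is in $Y$.

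For $I,I'\subseteq B$, write $I\approx I'$ if $\sqcap_M(I,J)=\sqcap_M(I',J)$ for all $J\subseteq E_F$. This relation has finitely many classes. Indeed, pick $e\in B$ and tidy representations of $M\del e$ and $M/e$. In both, $B-e$ has finite boundary. The class of $I$ is determined by whether $e\in I$ and by the two states of $I-e$. So we may assume that the set
\[
\{(\text{class of $I$},\ \text{state of $I$ on $Y$ in $R_i$}) : I\subseteq B\}
\]
does not depend on $i$.

Let $R$ be obtained from disjoint copies of $R_g|E_F$ and $R_1|B$ by identifying the two copies of $Y$. It is a gain graph on $E(M)$. It is aligned with $F$, once we make the vertices of $Y$ exceptional.

\begin{claim}\label{cl:candidate}
$M[R]\del D_i=M\del D_i$ for every $i$.
\end{claim}

\begin{subproof}
The two matroids agree on $B$ and on $E_F$. Let $I\subseteq B$ and $J\subseteq E_F-D_i$. Since $R_i$ and $R_g$ agree on the parts that meet $J$, Lemma \ref{lem:state} shows that $J$ has the same state on $Y$ in $R_i$ as in $R$. Choose $I'\approx I$ whose state on $Y$ in $R_i$ equals that of $I$ in $R_1$. By Lemma \ref{lem:state} again,
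\[
\sqcap_{M[R]}(I,J)=\sqcap_{M[R_i]}(I',J)=\sqcap_M(I',J)=\sqcap_M(I,J).\qedhere
\]
\end{subproof}

Since $M\ne M[R]$, there is a minimal incriminating set $I$. It is a circuit of one of the two matroids and is independent in the other. Neither matroid has loops, so $|I|\ge2$.

All but finitely many vertices of $F$ have degree at least three in $F$. So $|F|-|V(F)|$ is infinite, and $E_F$ has infinite nullity in $M$. As $I$ has nullity at most one, there is a good element $f\in E_F-I$. Both $R$ and $R_f$ are aligned with some cofinite $F'\subseteq F$, and $I$ is a circuit in one of them. Discard the finitely many $i$ for which $W_i$ meets an edge of $F-F'$.

Apply Lemma \ref{lem:reroute} to $F'$ and these two graphs. It gives a set $I'$ that misses $f$ and some $D_i$, and has the same nullity as $I$ both in $M[R]$ and in $M[R_f]=M\del f$. So $I'$ incriminates $R$. This contradicts Claim \ref{cl:candidate}.
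\end{proof}

\section{Applications}\label{sec:app}

\subsection{Signed graphs and other groups}

Taking $\Gamma$ of order two gives the first nontrivial case.

\begin{corollary}
The class of signed-graphic matroids has finitely many excluded minors.
\end{corollary}

Combining Theorem \ref{thm:main} with the result of DeVos, Funk, and Pivotto \cite{DFP} on infinite groups settles the question for all groups.

\begin{corollary}
For any group $\Delta$, the class $\mathcal F(\Delta)$ has finitely many excluded minors if and only if $\Delta$ is finite.
\end{corollary}

\subsection{Definability and subclasses}

The presence of a fixed minor can be expressed in the monadic second-order logic of matroids; see \cite{FMN}. So we obtain the second assertion of \cite[Conjecture 1.3]{FMN} for the whole class.

\begin{corollary}
For every finite group $\Gamma$, the class $\FG$ is definable in monadic second-order logic.
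\end{corollary}

An excluded minor for a minor-closed subclass of $\FG$ either belongs to $\FG$ or is an excluded minor for $\FG$. Hence Conjectures 1.3 and 1.4 of \cite{FMN} are equivalent:

\begin{corollary}
Let $\Gamma$ be finite. Every minor-closed subclass of $\FG$ has finitely many excluded minors if and only if $\FG$ is well-quasi-ordered by minors.
\end{corollary}

We do not address well-quasi-ordering in this paper.

\end{document}
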